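\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\D{\partial}
\def\al{\alpha}
\def\la{\lambda}
\def\eps{\epsilon}
\def\XX{\mathcal X}
\def\EE{\mathcal E}
\def\TT{\mathcal T}
\def\RR{\mathcal R}
\def\LL{\mathcal L}
\def\WW{\mathcal W}
\def\UU{\mathcal S}
\def\YY{\mathcal Y}
\def\FF{\mathcal F}
\def\bb{\mathfrak b}
\def\tP{\tilde\Pi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{abstract}
We study gravity water waves in two dimensions and infinite depth, with surface slope in $H^s$ and velocity in $H^{s+1/2}$. Scaling corresponds to $s=1/2$. Strichartz estimates with the optimal gain were known in $L^2$ in time for $s>7/8$, and local well-posedness was known for $s\geq 3/4$ under a smallness condition. For every $s\geq 5/8$ and data of any size, we prove the full $L^4L^\infty$ Strichartz estimate. We also prove local well-posedness, with unconditional uniqueness and Lipschitz dependence in the energy norm. For $1/2<s<5/8$, both the Strichartz estimate and the Lipschitz dependence fail.
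\end{abstract}

\title[Sharp Strichartz estimates for 2D gravity waves]{Sharp Strichartz Estimates and Low Regularity Solutions for 2D Gravity Water Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

We study the local theory of gravity water waves in two space dimensions. The fluid is incompressible and irrotational, its depth is infinite, and there is no surface tension. Let $\Omega_t$ be the fluid domain and $\Sigma_t$ its boundary. With gravity normalized to $1$, the velocity potential $\phi$ satisfies
\begin{equation}\label{euler}
\Delta\phi=0\ \text{ in }\Omega_t,\qquad \D_t\phi+\tfrac12|\nabla\phi|^2+y=0\ \text{ on }\Sigma_t,
\end{equation}
and $\Sigma_t$ moves with velocity $\nabla\phi$. Throughout, $s$ is the Sobolev index of the slope of the surface, so the velocity on the surface lies in $H^{s+1/2}$. The scale invariant index is $s=1/2$. The index used in \cite{ABZ1,ABZ2,Ai1,Ai2} is our $s+1/2$.

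Well-posedness for large Sobolev data is due to Wu \cite{Wu1}. Energy estimates lowered the threshold to $s>1$ in Alazard-Burq-Zuily \cite{ABZ1}, and to $s=1$ in Hunter-Ifrim-Tataru \cite{HIT}. Strichartz estimates with derivative losses then gave $s>23/24$ in \cite{ABZ2} and $s>9/10$ in \cite{Ai1}. In \cite{Ai2}, Ai obtained the optimal gain of $1/8$ derivative up to an $\eps$, in $L^2$ in time, and with it well-posedness for $s>7/8$. The $L^4$ estimate was left open there.

The best result so far is that of Ai-Ifrim-Tataru \cite{AIT}. They proved well-posedness in infinite depth for $s\geq3/4$, provided that a scale invariant pointwise norm of the data is small. Their proof rests on balanced cubic energy estimates and does not use dispersion. They announce a further improvement based on Strichartz estimates. We recall the range $s>5/8$ being presented in lectures as work in progress, but we know of no written proof. Ifrim-Pineau-Tataru \cite{IPT} recently treated small data in dimensions three and higher, leaving dimension two for future work.

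In this article we reach the endpoint $s=5/8$ with no smallness assumption, and we show that the Strichartz estimate fails below it.

\subsection{Holomorphic formulation}
We use the formulation of \eqref{euler} in \cite{HIT}. Let $P$ be the projection onto negative frequencies and $\bar P=I-P$. A function on $\R$ is \emph{holomorphic} if its spectrum lies in $(-\infty,0]$. The surface is parametrized by the boundary values $Z=\al+W$ of a conformal map from the lower half-plane, and $R$ is the complex velocity on it. Both $W$ and $R$ are holomorphic, and
\begin{equation}\label{ww}
D_tW=\bar R-b,\qquad D_tR=i(1-AU),\qquad D_t=\D_t+b\D_\al,
\end{equation}
where
$$U=1/Z_\al,\qquad b=2\Re P[\bar UR],\qquad A=1+a,\qquad a=2\Im P[R\bar R_\al].$$
The Taylor sign condition is automatic, since $a\geq0$.

Let $\XX^s$ be the space of holomorphic pairs with finite norm
$$\|(W,R)\|_{\XX^s}=\|\langle D\rangle^{s+1}(W,R)\|_{L^2\times\dot H^{-1/2}},$$
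and let $\XX^\infty=\bigcap_s\XX^s$. Thus $\XX^{-1}$ is the energy norm, and $\XX^s$ controls $(W_\al,R)$ in $H^s\times H^{s+1/2}$. A pair is \emph{admissible} if $Z_\al$ is bounded away from zero in the lower half-plane. This condition is open in $\XX^s$ for $s>1/2$. The surface need not be a graph.

We use the following form of \cite[Theorem 1]{HIT}. Admissible data in $\XX^\infty$ have a unique local solution in $\XX^\infty$, which can be continued as long as $\|U\|_{L^\infty}$ and the $\XX^2$ norm stay bounded. We call these solutions \emph{smooth}. By the bounds for the linearized equation in \cite{HIT} and interpolation, they depend differentiably on parameters in the data.

\subsection{Strichartz estimates and local well-posedness}
Our main result is the following.

\begin{thm}\label{main}
For each $K_1>0$ there is $T>0$ with the following property. Let $(W_0,R_0)\in\XX^\infty$ be admissible, with
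$$\|(W_0,R_0)\|_{\XX^{5/8}}+\|U_0\|_{L^\infty}\leq K_1.$$
Then the smooth solution of \eqref{ww} exists on $I=[0,T]$, where $\|U\|_{L^\infty}\leq2K_1$, and for every $s\geq5/8$,
\begin{equation}\label{str}
\|(W,R)\|_{L^\infty(I;\XX^s)}+\|W_\al\|_{L^4(I;B^{s-3/8}_{\infty,2})}+\|R\|_{L^4(I;B^{s+1/8}_{\infty,2})}\leq C\big(1+\|(W_0,R_0)\|_{\XX^s}\big).
\end{equation}
The constant $C$ depends only on $s$, $K_1$ and $\|(W_0,R_0)\|_{\XX^{s-1/16}}$.
\end{thm}

Together with an estimate for the linearized equation, this gives well-posedness.

\begin{thm}\label{lwp}
Let $s\geq5/8$ and let $(W_0,R_0)\in\XX^s$ be admissible. There is $T>0$, depending only on $\|(W_0,R_0)\|_{\XX^{5/8}}+\|U_0\|_{L^\infty}$, such that \eqref{ww} has a unique admissible solution in $C([0,T];\XX^s)$. Moreover:
\begin{enumerate}[i)]
\item the solution satisfies \eqref{str};
\item the solution map is continuous from an $\XX^s$ neighborhood of the data to $C([0,T];\XX^s)$;
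\item on this neighborhood it is Lipschitz from the $\XX^{-1}$ norm to $C([0,T];\XX^{-1})$.
\end{enumerate}
\end{thm}

The range of $s$ in both theorems is optimal, in the following sense.

\begin{thm}\label{sharp}
Let $1/2<s<5/8$. There are times $T_n\to0$ and smooth solutions $z_n=(W_n,R_n)$ and $z_n'$ on $[0,T_n]$, whose data tend to zero in $\XX^s$, such that
$$\|\D_\al W_n\|_{L^4([0,T_n];B^{s-3/8}_{\infty,\infty})}\to\infty,\qquad
\frac{\|z_n(T_n)-z_n'(T_n)\|_{\XX^{-1}}}{\|z_n(0)-z_n'(0)\|_{\XX^{-1}}}\to\infty.$$
\end{thm}

\begin{rem}
We comment on the scope of these results.
\begin{itemize}
\item The exponents in \eqref{str} are exactly those of the linear flow $e^{it|D|^{1/2}}$. In the normalization of \cite{Ai2}, the well-posedness threshold moves from $11/8$ there, and $5/4$ in \cite{AIT}, to $9/8$.
\item Unlike \cite{Ai2}, we do not allow a bottom. Also, \eqref{str} concerns the nonlinear solution, rather than an arbitrary solution of the associated paradifferential equation.
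\item Theorem \ref{sharp} does not exclude a merely continuous solution map for $1/2<s<5/8$. We do not settle that question.
\end{itemize}
\end{rem}

\subsection{Overview of the argument}
The proof has three parts.

First, we pass to the coordinate $x$ defined by $dx=A|Z_\al|^2d\al$. In it the material derivative is $\D_t+\beta\D_x$, and an exact identity shows that $\beta_x$ is cubic in the solution. The use of a change of coordinates to remove quadratic terms goes back to Wu \cite{Wu2}, whose coordinate is different. A paradifferential version of the identity is used in \cite{AIT}.

Second, $P[\bar U(U-1)]$ and $P[\bar UR]$ are normal form variables, and this change of unknowns is invertible for data of any size. Their dyadic pieces in $x$ combine into solutions of
$$(\D_t+\beta\D_x\pm iA|D_x|^{1/2})u=f.$$
The source $f$ obeys a balanced cubic bound. This notion, and the control norm we use for it, are from \cite{AIT}.

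Third, we prove lossless Strichartz estimates for this equation. At frequency $\la$, the coefficients are too rough for a parametrix based on $L^1_tL^\infty_x$ bounds. However, they are built from lower frequency waves, which travel faster than the wave packets at frequency $\la$. Local smoothing therefore improves their regularity along those packets. This idea comes from \cite{Ai2}. Our phase space argument is a variant of those of Koch-Tataru \cite{KT} and Marzuola-Metcalfe-Tataru \cite{MMT}. Since $\beta_x$ is cubic and $a$ is quadratic, the improvement suffices at $s=5/8$.

Section \ref{s:not} fixes notation. Sections \ref{s:coord}--\ref{s:freq} carry out the reduction. Sections \ref{s:ls} and \ref{s:wp} contain the linear estimates, and Section \ref{s:str} proves Theorem \ref{main}. Sections \ref{s:lwp} and \ref{s:sharp} prove Theorems \ref{lwp} and \ref{sharp}.

\section{Notation}\label{s:not}

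\subsection{Frequency decomposition}
Frequencies $\la,\mu,\nu$ range over $1,2,4,\dots$. The symbol of $S_{\leq\la}$ is smooth, takes values in $[0,1]$, equals $1$ for $|\xi|\leq\la$, and vanishes for $|\xi|\geq2\la$. Set $S_1=S_{\leq1}$, $S_\la=S_{\leq\la}-S_{\leq\la/2}$, $f_\la=S_\la f$, and $\Pi_\la=S_\la P$ for $\la\geq2$. We write $C^\gamma=B^\gamma_{\infty,\infty}$, $\delta_hf=f-f(\cdot-h)$, and
$$T_gf=\sum_{\la\geq16}g_{\leq\la/16}f_\la,\qquad \Delta(f,g)=fg-T_fg-T_gf.$$
We use freely the Moser and Sobolev product estimates (see \cite{BCD}), as well as
\begin{equation}\label{para}
\|T_fg\|_{H^\sigma}\lesssim\|f\|_{L^\infty}\|g\|_{H^\sigma},\qquad
\|fg-T_fg\|_{H^\sigma}\lesssim\|f\|_{H^{\sigma+\gamma}}\|g\|_{C^{-\gamma}},\qquad\sigma,\gamma>0.
\end{equation}

Let $\Pi$ have symbol $\phi(\xi/\la)$, with $\phi$ smooth and supported in $1/2\leq|\xi|\leq2$. Let $[g]_\gamma$ be the H\"older seminorm, $0<\gamma\leq1$. Then $\|[\Pi,g]\|_{L^p\to L^p}\lesssim\la^{-\gamma}[g]_\gamma$ by the kernel formula, and
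\begin{equation}\label{com}
\|[\Pi,g]f\|_{L^2}\lesssim[g]_\gamma\sum_{\nu\geq\la/8}\nu^{-\gamma}\|f_\nu\|_{L^2}+\|g_{\geq\la/8}\|_{L^2}\|f_{\leq\la/16}\|_{L^\infty}.
\end{equation}
Indeed, when $\nu\gg\la$, only frequencies of $g$ comparable to $\nu$ contribute to $[\Pi,g]f_\nu$.

\subsection{A priori quantities}
Fix $s\geq5/8$ and a smooth solution on $I=[0,T]$, with $T\leq1$. Set
$$\EE=\EE_s(t)=1+\|(W,R)\|_{\XX^s},\qquad N(t)=1+\|W_\al\|_{B^{1/4}_{\infty,2}}+\|R\|_{B^{3/4}_{\infty,2}}.$$
Let $K_0$ and $K$ be bounds on $I$ for
$$\EE_{s-1/16}+\|U\|_{L^\infty}\quad\text{and}\quad\EE_{\max(5/8,\,s-1/16)}+\|U\|_{L^\infty},$$
respectively. Implicit constants depend on $s$ and $K$. We write $\lesssim_{K_0}$ when they depend only on $s$ and $K_0$. In particular, $\|U\|_{B^{1/8}_{\infty,2}}+\|R\|_{B^{5/8}_{\infty,2}}\lesssim1$.

The symbol $d_\la$ denotes any sequence with $\|d\|_{\ell^2}\lesssim\EE$. If $\sigma>0$, then $\la^\sigma\sum_{\nu\gtrsim\la}\nu^{-\sigma}d_\nu$ is again such a sequence. Hence a sum of functions $F^\nu$ with frequencies $O(\nu)$ and $\|F^\nu\|_{L^2}\leq\nu^{-\sigma}d_\nu$ is $O(\EE)$ in $H^\sigma$.

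\subsection{Multilinear forms}
Define
\begin{align*}
B(f,g)&=\tfrac12\big(f|D|g+g|D|f-|D|(fg)\big)=\frac1{2\pi}\int\frac{\delta_hf\,\delta_hg}{h^2}\,dh,\\
E(f,g,w)&=B(f,gw)-gB(f,w)=-\tfrac12[[|D|,f],g]w.
\end{align*}
The symbol of $B$ is $\min(|\xi|,|\eta|)1_{\xi\eta<0}$. The form $E$ is symmetric in $f$ and $g$. Directly from the definitions,
\begin{equation}\label{leib}
D_tB(f,g)=B(D_tf,g)+B(f,D_tg)-E(f,b,g_\al)-E(g,b,f_\al).
\end{equation}

Call a norm \emph{stable} if it is monotone in $|f|$, and if operators acting at fixed time with kernels $O(\rho\langle\rho(\al-\al')\rangle^{-2})$ are bounded in it, uniformly in $\rho>0$. We use the stable norms $L^p_\al$, $L^p_tL^\infty_\al$, and the norms $\RR^p$ of Section \ref{s:ls}.

\begin{lem}\label{multi}
Let $\mu\leq\nu$, and let $X,X_j$ be norms from this list, related by H\"older's inequality. Then
\begin{align*}
\|B(f_\nu,g_\mu)\|_X&\lesssim\mu\|f_\nu\|_{X_1}\|g_\mu\|_{X_2},\\
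\|E(f_\nu,g_\mu,w)\|_X&\lesssim\mu\log(2\nu/\mu)\|f_\nu\|_{X_1}\|g_\mu\|_{X_2}\|w_{\leq4\nu}\|_{X_3}.
\end{align*}
Both expressions have frequencies $O(\nu)$.
\end{lem}

\begin{proof}
The operators $|D|S_{\leq\mu}$ and $|D|PS_{\leq\mu}$ have kernels $O(\mu^2\langle\mu h\rangle^{-2})$. So the definition of $B$ gives the first bound when both arguments have frequencies $O(\mu)$. For $\nu>16\mu$, use
$$B(f_\nu,g_\mu)=Pf_\nu\,|D|\bar Pg_\mu+\bar Pf_\nu\,|D|Pg_\mu.$$
The symbol of $E$ vanishes when the third frequency exceeds the sum of the other two in size, so we may replace $w$ by $w_{\leq4\nu}$. Now write $E=B(g_\mu,f_\nu w)-f_\nu B(g_\mu,w)$, and split the second argument of each $B$ dyadically above frequency $16\mu$.
\end{proof}

\subsection{Quantities from the water waves system}
Let $\TT f=P[\bar Uf]$, and set
$$V=U-1,\quad v=\TT V,\quad\bb=\TT R,\quad\omega=\bar UR_\al,\quad m=iB(R,\bar U),\quad M=-2\Re m,\quad c=A|U|^2.$$
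Comparing symbols, for holomorphic $f,g$ we have
\begin{equation}\label{toep}
P[f\bar g_\al]=iPB(f,\bar g),\qquad\D_\al\TT f=\bar Uf_\al+iB(f,\bar U).
\end{equation}
It follows that
\begin{gather*}
a=B(R,\bar R),\qquad|U|^2=1+v+\bar v,\qquad b=\bb+\bar\bb,\qquad\bb_\al=\omega+m,\\
b_\al=2\Re\omega-M,\qquad PM=P[V\bar R_\al-R\bar V_\al].
\end{gather*}
The first equation of \eqref{ww} gives $(D_t+b_\al)Z_\al=\bar R_\al$, and so
\begin{equation}\label{DU}
D_tU=U(\omega-M),\qquad D_t|U|^2=|U|^2(b_\al-M).
\end{equation}

\begin{lem}\label{basic}
For $\sigma>0$, the operator $\TT$ and its inverse $P\bar Z_\al$ are bounded on holomorphic functions in $H^\sigma$ and in $L^2\cap B^\sigma_{\infty,2}$, with norms depending only on $\|(U,Z_\al)\|_{L^\infty}$. Further,
\begin{gather*}
\|(V,v,a)\|_{H^s}+\|\bb\|_{H^{s+1/2}}+\|\omega\|_{H^{s-1/2}}\lesssim\EE,\\
\|(U,v)\|_{B^{1/4}_{\infty,2}}+\|\bb\|_{B^{3/4}_{\infty,2}}+\|a\|_{C^{3/8}}+\|(\omega,m)\|_{C^{-1/4}}\lesssim N,\\
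\|a\|_{H^{s+1/4}}+\|m\|_{H^{s-1/4}}\lesssim N\EE,\qquad\|a\|_{C^{1/2}}+\|m\|_{L^\infty}\lesssim N^2.
\end{gather*}
\end{lem}

\begin{proof}
For holomorphic $f$, the product $\bar Uf_{\leq\nu/16}$ has no frequencies below $-\nu/8$. Hence
\begin{equation}\label{high}
\Pi_\nu\TT f=\Pi_\nu[\bar Uf_{\geq\nu/8}],
\end{equation}
and the same holds with $\bar Z_\al$ in place of $\bar U$. This proves the first statement. With Moser's estimate, it gives the bounds for $U$, $v$ and $\bb$.

For $a$ and $m$, sum Lemma \ref{multi} with the lower frequency factor in $L^\infty$. The only sum which is not geometric is the one for $\|m\|_{L^\infty}$. There the terms are bounded by
$$\min\big((\mu/\nu)^{3/4},(\nu/\mu)^{1/4}\big)\cdot\nu^{3/4}\|R_\nu\|_{L^\infty}\cdot\mu^{1/4}\|V_\mu\|_{L^\infty},$$
and Schur's test applies. Taking $s=5/8$ gives $\|m\|_{C^{-1/4}}\lesssim\|m\|_{H^{3/8}}\lesssim N$. The bounds for $\omega$ follow from \eqref{para} and $\omega=\bb_\al-m$.
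\end{proof}

Choose a frequency envelope $n_\la$ which dominates $\la^{1/4}\|f_\la\|_{L^\infty}$ for $f=U,v,|U|^2,c$, and $\la^{3/4}\|f_\la\|_{L^\infty}$ for $f=R,\bb$. We may assume that
$$\sum n_\la^2\lesssim N^2,\qquad n_\la\geq N\la^{-1/100},\qquad n_{2\la}/n_\la\in[2^{-1/100},2^{1/100}].$$
By \eqref{high} and the kernel formula for $[\D^j\Pi_\nu,\bar U]$, for $\nu\geq2$ and $j=0,1$,
\begin{equation}\label{freeze}
\|\D^j(\TT f)_\nu-\bar U\D^jf_\nu\|_{L^p}\lesssim\nu^{j-1/4}n_\nu\|f_{\geq\nu/8}\|_{L^p}.
\end{equation}
For $\nu=1$, $f\in\{V,R\}$ and $p\geq2$, the left side is $O(1)$.

Lastly, we consider low frequencies. For holomorphic functions,
\begin{equation}\label{low}
\|fg\|_{\dot H^{-1/2}}\lesssim\|f\|_{H^{5/8}}\|g\|_{\dot H^{-1/2}},\qquad\|R_\al w\|_{\dot H^{-1/2}}\lesssim\|R\|_{H^{9/8}}\|w\|_{L^2}.
\end{equation}
With $H^{-1/2}$ on the left, these bounds are standard. At an output frequency $\xi\in[-1,0]$, only input frequencies in $[\xi,0]$ contribute, so Cauchy-Schwarz gains a factor $|\xi|^{1/2}$. Now \eqref{ww} can be written as
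\begin{equation}\label{field}
W_t=\bar R-bZ_\al,\qquad R_t=U\big(R_\al W_t+\D_\al(iW-P|R|^2)\big).
\end{equation}
By \eqref{low}, the right side is a continuous map from admissible pairs in $\XX^{5/8}$ to $\XX^{-1}$, and $\|\D_t(W,R)\|_{\XX^{-1}}\lesssim1$.

\section{An Almost Lagrangian Coordinate}\label{s:coord}

In this section we construct a coordinate in which the gradient of the transport field is cubic.

\subsection{A vector field identity}

\begin{prop}\label{cubic}
The function $e=M+A^{-1}D_ta$ satisfies
\begin{equation}\label{eid}
Ae=2\Re\big[iE(R,a,\bar U)-E(R,b,\bar R_\al)\big].
\end{equation}
Let $E^\nu$ be the part of the right side in which $\nu$ is the larger of the dyadic frequencies of the first two arguments. Then
\begin{equation}\label{Enu}
\|E^\nu\|_{L^2}\lesssim N^2\nu^{-s}d_\nu,\qquad\|E^\nu\|_{L^\infty}\lesssim\min(N^2\nu^{-1/8},N^3\nu^{-1/4}).
\end{equation}
In particular, $\|e\|_{L^\infty}\lesssim N^2$ and $\|e\|_{H^s}\lesssim N^2\EE$.
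\end{prop}

\begin{proof}
By \eqref{leib}, $D_ta=2\Re[B(R,D_t\bar R)-E(R,b,\bar R_\al)]$. By \eqref{ww},
$$B(R,D_t\bar R)=iB(R,A\bar U)=Am+iE(R,a,\bar U).$$
Since $2\Re m=-M$, this is \eqref{eid}.

For \eqref{Enu}, apply Lemma \ref{multi} with
$$\|\D R_{\leq\mu}\|_{L^\infty}+\mu\|(R_\mu,b_\mu)\|_{L^\infty}\lesssim\mu^{1/4}N,\qquad\|a_\mu\|_{L^\infty}\lesssim\mu^{-1/2}N^2.$$
The terms of $E^\nu$ with $R$ or $b$ at frequency $\nu$ are bounded in $L^p$ by
\begin{equation}\label{type1}
\nu^{1/2}N^2\|(R_\nu,b_\nu)\|_{L^p}.
\end{equation}
The remaining terms have $a$ at frequency $\nu$, and are bounded by
\begin{equation}\label{type2}
\|a_\nu\|_{L^p}\sum_{\mu\leq\nu}\mu\log(2\nu/\mu)\|R_\mu\|_{L^\infty}\lesssim\|a_\nu\|_{L^p}\min(\nu^{1/4}N,\nu^{3/8}).
\end{equation}
Lemma \ref{basic} now gives \eqref{Enu}. The bounds for $e$ follow by summing and multiplying by $A^{-1}$.
\end{proof}

Define
$$x=k(t,\al)=\int_0^\al A|U|^{-2}\,d\al',\qquad\beta=D_tk.$$
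By \eqref{DU}, $D_t\log k_\al=e-b_\al$. Hence $\beta_\al=(D_t+b_\al)k_\al=ek_\al$. In the coordinates $(t,x)$ we therefore have
\begin{equation}\label{xcoord}
D_t=\D_t+\beta\D_x,\qquad\beta_x=e,\qquad|U|^2\D_\al=A\D_x.
\end{equation}
For a smooth solution, $e\in L^1$ by Lemma \ref{multi}, so $\beta$ is bounded. We use the same letter for a function in either coordinate. A superscript $x$ marks Fourier multipliers in $x$.

\subsection{Changing coordinates}
We have $k_\al\approx1$ and $\|k_\al^{\pm1}-1\|_{H^{s-1/16}}\lesssim_{K_0}1$. It follows that the norms
$$H^\sigma\quad(0\leq\sigma\leq s+\tfrac34),\qquad B^\sigma_{\infty,q}\quad(0<\sigma\leq s+\tfrac14)$$
are equivalent in the two coordinates, with constants depending only on $K_0$. For $H^\sigma$, interpolate between $\sigma=0$ and $\sigma=1$, and then induct using $\D_x=k_\al^{-1}\D_\al$. For the Besov spaces, interpolate between H\"older spaces.

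We also need to compare convolutions. Let $\phi$ be Schwartz, and write $\phi_\rho=\rho\phi(\rho\,\cdot)$ for real $\rho\gtrsim1$. At the point with coordinate $\al$,
\begin{equation}\label{kernel}
\big|\phi_\rho*_xG-\phi_{\rho k_\al(\al)}*_\al G\big|\lesssim\int\rho\langle\rho h\rangle^{-4}\sup_{|h'|\leq|h|}\|\delta_{h'}k_\al\|_{L^\infty}\,|\delta_hG(\al)|\,dh.
\end{equation}
Indeed, in the variable $h$ the two kernels are $\phi_\rho(k(\al)-k(\al-h))k_\al(\al-h)$ and $\phi_\rho(k_\al(\al)h)k_\al(\al)$. They have the same integral, so we may subtract $G(\al)$ from $G$. The mean value theorem bounds their difference.

The next lemma shows that the change of coordinates nearly preserves the sign of the frequency.

\begin{lem}\label{leak}
Let $1/16\leq\gamma\leq1/4$, $\gamma\leq\sigma\leq s+3/4$ and $\theta<1$. If $\bar G$ is holomorphic, then
$$\|P^xG\|_{H^\sigma}\lesssim_{K_0}\|k_\al\|_{B^\gamma_{\infty,2}}\|G\|_{H^{\sigma-\gamma}}+\|k_\al-1\|_{H^{\sigma-\theta}}\|G\|_{C^\theta}.$$
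The same bound holds for $\bar P^xG$ if $G$ is holomorphic.
\end{lem}

\begin{proof}
Suppose first that $\sigma<1+\gamma$. Apply \eqref{kernel} to the kernel of $\Pi^x_\la$. The convolution in $\al$ vanishes, because $G$ has no negative frequencies. The supremum in \eqref{kernel} is at most $\la^{-\gamma}c_\la\langle\la h\rangle$, where $\|c_\la\|_{\ell^2}\lesssim\|k_\al\|_{B^\gamma_{\infty,2}}$. Also $\|\delta_hG\|_{L^2}\lesssim|h|^{\sigma-\gamma}\|G\|_{H^{\sigma-\gamma}}$. This gives the claim, with the first term alone on the right.

For $\sigma\geq1+\gamma$, put $g=k_\al^{-1}-1$ and write
$$\D_xG=(G_\al+T_gG_\al)+(gG_\al-T_gG_\al).$$
The first term has no negative frequencies in $\al$, and we treat it by induction with $(\sigma-1,\theta-1)$. By \eqref{para}, the second is bounded in $H^{\sigma-1}$ by $\|g\|_{H^{\sigma-\theta}}\|G\|_{C^\theta}$.
\end{proof}

\section{Normal Form Variables}\label{s:nf}

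In this section we show that the quadratic terms in the equations for $(v,\bb)$ have only positive frequencies.

\begin{prop}\label{nf}
We have
$$D_tv-|U|^2\bb_\al=F_1+G_1,\qquad\D_\al(D_t\bb-G_2)+iAv_\al=F_2,$$
where $\bar G_1$ and $\bar G_2$ are holomorphic, and
\begin{gather*}
\|F_1\|_{H^s}+\|F_2\|_{H^{s-1/2}}\lesssim N^2\EE,\\
\|G_1\|_{H^{s-1/4}}+\|G_2\|_{H^{s+1/4}}\lesssim N\EE,\qquad\|G_1\|_{C^0}+\|G_2\|_{C^{1/2}}\lesssim N^2.
\end{gather*}
\end{prop}

\begin{proof}
\emph{Step 1. The first equation.} Let $\Lambda=D_tv-|U|^2\bb_\al$, $F_1=P\Lambda$ and $G_1=\bar P\Lambda$. Since $v_t$, $\bb v_\al$ and $v\bb_\al$ are holomorphic,
$$G_1=\bar P[\bar\bb v_\al-\bar v\bb_\al]=-i\bar P[B(v,\bar\bb)-B(\bb,\bar v)].$$
This is estimated like $m$ in Lemma \ref{basic}. By \eqref{DU}, $\Lambda+\bar\Lambda=-|U|^2M$. Hence
\begin{equation}\label{F1}
F_1=P[v\bar\bb_\al-\bb\bar v_\al]-P[|U|^2M].
\end{equation}
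In particular $\|F_1\|_{L^2}\lesssim N\EE$, which takes care of the lowest frequencies.

\emph{Step 2. The bound for $F_1$.} Let $(f,g)$ be $(V,R)$ or $(R,V)$, and write $\tilde f=\TT f$, $\tilde g=\TT g$. Put $\gamma_V=1/4$ and $\gamma_R=3/4$, so that $\gamma_f+\gamma_g=1$. Then
$$\|f_{\geq\nu/8}\|_{L^2}\lesssim\nu^{1/4-s-\gamma_f}d_\nu,\qquad\|\D(g,\tilde g)_{\leq2\nu}\|_{L^\infty}\lesssim\nu^{1-\gamma_g}N.$$
By \eqref{freeze},
\begin{align*}
\|\tilde f_\nu-\bar Uf_\nu\|_{L^2}&\lesssim N\nu^{-s-\gamma_f}d_\nu,\\
\|\D\tilde g_{\leq2\nu}-\bar U\D g_{\leq2\nu}\|_{L^\infty}&\lesssim\sum_{\mu\leq2\nu}\mu^{3/4-\gamma_g}n_\mu^2\lesssim\nu^{3/4-\gamma_g}N^2.
\end{align*}
Therefore
$$\tilde f_\nu\,\D\bar{\tilde g}_{\leq2\nu}=|U|^2f_\nu\,\D\bar g_{\leq2\nu}+O_{L^2}(N^2\nu^{-s}d_\nu),\qquad\|f_\nu\D\bar g_{\leq2\nu}\|_{L^2}\lesssim N\nu^{1/4-s}d_\nu.$$
For holomorphic $f,g$ we have $\Pi_\la[f\bar g_\al]=\sum_{\nu\geq\la/4}\Pi_\la[f_\nu\D\bar g_{\leq2\nu}]$. Since $[\Pi_\la,|U|^2]$ has norm $O(N\la^{-1/4})$, we obtain
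$$\Pi_\la[\tilde f\,\bar{\tilde g}_\al]=|U|^2\,\Pi_\la[f\bar g_\al]+O_{L^2}(N^2\la^{-s}d_\la).$$
Subtracting the two cases gives $|U|^2\Pi_\la M$ as the main term. Thus by \eqref{F1},
$$\Pi_\la F_1=-[\Pi_\la,|U|^2]M+O_{L^2}(N^2\la^{-s}d_\la).$$
The commutator obeys the same bound as the error, by \eqref{com} with $\gamma=1/4$ and Lemma \ref{basic}.

\emph{Step 3. The second equation.} We have $\D_\al D_t\bb=(D_t+b_\al)(\omega+m)$. By \eqref{ww}, \eqref{DU} and \eqref{toep},
\begin{align*}
(D_t+b_\al)\omega&=-i\bar U(AU)_\al+\omega(\bar\omega-M)\\
&=-iAv_\al-AB(U,\bar U)+|U|^2(|R_\al|^2-ia_\al)-\omega M.
\end{align*}
Since $D_t\bar U=|U|^2\bar R_\al-\bar UM$, the rule \eqref{leib} gives
\begin{align*}
D_tm={}&AB(U,\bar U)+E(\bar U,a,U)+i|U|^2B(R,\bar R_\al)+iE(R,|U|^2,\bar R_\al)\\
&-iB(R,\bar UM)-iE(R,b,\bar U_\al)-iE(\bar U,b,R_\al).
\end{align*}
Comparing symbols,
$$|R_\al|^2-ia_\al+iB(R,\bar R_\al)=|R_\al|^2-iB(R_\al,\bar R)=-i\bar Pa_\al.$$
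We conclude that $\D_\al D_t\bb+iAv_\al=-i|U|^2\bar Pa_\al+\mathcal C$, where
\begin{align*}
\mathcal C={}&iE(R,|U|^2,\bar R_\al)-iE(R,b,\bar U_\al)-iE(\bar U,b,R_\al)\\
&+E(\bar U,a,U)-iB(R,\bar UM)-\omega M+b_\al m.
\end{align*}
Let $G_2=-i\D_\al^{-1}T_{|U|^2}\bar Pa_\al$. Its bounds follow from those for $a$. By \eqref{para} with $\gamma=1/2$, the rest of $|U|^2\bar Pa_\al$ is $O(N^2\EE)$ in $H^{s-1/2}$.

\emph{Step 4. The bound for $\mathcal C$.} Use Lemma \ref{multi}, placing in $L^2$ whichever of the first two arguments has the higher frequency $\nu$. Each of the first three terms contains three functions with H\"older exponents $\gamma_1,\gamma_2,\gamma_3\in\{1/4,3/4\}$, of sum $7/4$. Its $\nu$-piece is bounded in $L^2$ by
$$\nu^{1/4-s-\gamma_1}d_\nu\cdot\nu^{1-\gamma_2}N\cdot\nu^{1-\gamma_3}N=N^2\nu^{1/2-s}d_\nu.$$
The $\nu$-piece of $E(\bar U,a,U)$ is bounded by
$$\nu^{-s}d_\nu\cdot\nu^{1/2}N^2+N\nu^{-s-1/4}d_\nu\cdot\nu^{3/4}N.$$
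By \eqref{para}, $\bar UM$ is $O(N\EE)$ in $H^{s-1/4}$, and it is $O(N^2)$ in $L^\infty$. So the $\nu$-piece of $B(R,\bar UM)$ is bounded by
$$\nu^{-s-1/2}d_\nu\cdot\nu N^2+N\nu^{1/4-s}d_\nu\cdot\nu^{1/4}N.$$
All of these sum in $H^{s-1/2}$, since $s>1/2$. For the last two terms of $\mathcal C$, use \eqref{para} with $\gamma=1/4$.
\end{proof}

\section{Frequency Localization}\label{s:freq}

In this section we reduce to scalar equations at a single frequency. For $\la\geq2$, define
$$u_\la^\pm=\Pi^x_\la\big(v\pm|D_x|^{1/2}\bb\big),\qquad\|u\|_s^2=\sum_{\pm,\la}\la^{2s}\|u^\pm_\la\|_{L^2}^2.$$

\begin{prop}\label{reduce}
We have
$$(\D_t+\beta\D_x\pm iA|D_x|^{1/2})u^\pm_\la=f^\pm_\la,\qquad\|f^\pm_\la\|_{L^2}\lesssim N^2\la^{-s}d_\la.$$
\end{prop}

\begin{proof}
Write $\Pi=\Pi^x_\la$, $\Pi'=|D_x|^{1/2}\Pi$ and $\Pi''=\D_x^{-1}\Pi'$. By \eqref{xcoord} and Proposition \ref{nf},
\begin{align*}
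D_t\Pi v-A\Pi\bb_x&=\Pi(F_1+G_1)-[\Pi,\beta]v_x+[\Pi,a]\bb_x,\\
D_t\Pi'\bb+iA\Pi'v&=\Pi''(F_2/k_\al)+\Pi'G_2-[\Pi',\beta]\bb_x-i[\Pi'',a]v_x.
\end{align*}
On negative frequencies $\D_x=-i|D_x|$. So the sum and difference of the left sides are the operators in the statement, applied to $u_\la^\pm$.

The terms with $F_j$ are bounded directly. For the terms with $G_j$, use Lemma \ref{leak} with $\gamma=1/4$ and $(\sigma,\theta)=(s,0)$ or $(s+1/2,1/2)$. For the commutators, use \eqref{com} with
\begin{gather*}
[\beta]_1+[a]_{1/2}\lesssim N^2,\qquad\|\beta_x\|_{H^s}\lesssim N^2\EE,\qquad\|a\|_{H^{s+1/4}}\lesssim N\EE,\\
\|\D_xv_{\leq\la}\|_{L^\infty}+\la^{1/2}\|\D_x\bb_{\leq\la}\|_{L^\infty}\lesssim\min(\la^{7/8},\la^{3/4}N).
\end{gather*}
In the last bound, take the first alternative against $\beta$ and the second against $a$.
\end{proof}

We can recover the original unknowns from $u$.

\begin{prop}\label{recover}
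We have $\|u\|_s\lesssim_{K_0}\EE_s\lesssim_{K_0}1+\|u\|_s$, and
\begin{equation}\label{recB}
\|W_\al\|_{B^{s-3/8}_{\infty,2}}+\|R\|_{B^{s+1/8}_{\infty,2}}\lesssim\EE_s+\Big(\sum_{\pm,\la}\la^{2s-3/4}\|u^\pm_\la\|_{L^\infty}^2\Big)^{1/2}.
\end{equation}
For $\nu$ large, and with $\mathcal K_\rho$ the convolution in $x$ with $\rho\langle\rho x\rangle^{-2}$,
\begin{equation}\label{recP}
|R_\nu|+|b_\nu|\lesssim\nu^{-1/2}\sum_{\pm,\ \la\approx\nu}\mathcal K_\nu|u^\pm_\la|+\nu^{-1}N^2.
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{basic} and Moser's estimate, we may replace $(W_\al,R)$ by $(v,\bb)$ in the norms. We may also measure these in $x$. Their negative frequency parts in $x$ are determined by $u$, up to the lowest frequencies.

For their positive frequency parts, apply Lemma \ref{leak} with $\gamma\in\{1/16,1/8\}$. Take $\theta=\gamma$ for $v$ and $\theta=\gamma+1/2$ for $\bb$. This gives
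$$\|\bar P^x(v,\bb)\|_{H^s\times H^{s+1/2}}\lesssim_{K_0}1,\qquad\|\bar P^x(v,\bb)\|_{H^{s+1/8}\times H^{s+5/8}}\lesssim\EE_s.$$
The first bound gives the norm equivalence. The second gives \eqref{recB}, by Sobolev embedding.

For \eqref{recP}, apply \eqref{kernel} to $G=\bb$ and the kernel $\phi_\nu$ of $\Pi_\nu$, with $\rho=\nu/k_\al(\al)$. The right side of \eqref{kernel} is $O(\nu^{-1}N^2)$. The convolution in $x$ involves only negative frequencies comparable to $\nu$. Finally, $R_\nu=\bar Z_\al\bb_\nu+O(\nu^{-1}N^2)$ by \eqref{freeze}.
\end{proof}

\section{Local Smoothing Estimates}\label{s:ls}

In this section and the next, $\beta$ and $A\geq1$ are arbitrary real functions on $I\times\R$, smooth and bounded with all their derivatives. Constants depend only on $\sup A$. We assume that
$$\Theta(t)=\|\beta_x\|_{L^\infty}+\|A\|_{C^{1/2}}\quad\text{satisfies}\quad\int_I\Theta\,dt\leq\tfrac12.$$
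Here we normalize the $C^{1/2}$ norm so that $\Theta\geq1$.

Fix $\la$, and let $J_j=[-2^j\la,-2^{-j}\la]$. Let $h(\xi)=\pm|\xi|^{1/2}\chi(\xi/\la)$, where $\chi\in C_0^\infty(-\infty,0)$ is a fixed real cutoff with $\chi(\xi/\la)=1$ on $J_{10}$. We consider functions $u$ with frequencies in $J_1$ which solve
\begin{equation}\label{lin}
(\D_t+\beta\D_x+iAh(D))u=f,
\end{equation}
and we put $\mathcal N=\|u(0)\|_{L^2}+\|f\|_{L^1L^2}$.

If $\Pi$ has symbol $\phi(\xi/\la)$ with $\phi\in C^\infty_0$, the kernel formula gives
\begin{equation}\label{com2}
\|[\Pi,\beta\D_x]\|_{L^2\to L^2}+\la^{1/2}\|[\Pi,A]\|_{L^2\to L^2}\lesssim\Theta.
\end{equation}
In particular,
\begin{equation}\label{energy}
\frac d{dt}\|u\|_{L^2}\leq C\Theta\|u\|_{L^2}+\|f\|_{L^2},\qquad\|u\|_{L^\infty L^2}\lesssim\mathcal N.
\end{equation}

Let $\Phi(t,y)$ be the flow of $\beta$, so that $1/2\leq\Phi_y\leq2$. We measure functions along curves which move slowly relative to this flow:
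$$\|F\|_{\RR^p(\varpi)}=\sup\big\{\|F(t,\Phi(t,y(t)))\|_{L^p(I)}\ :\ y\text{ Lipschitz},\ |\dot y|\leq\varpi\big\}.$$
This class of curves is invariant under translations in $y$. By Minkowski's inequality, the norms are therefore stable, in $x$ or in any uniformly bilipschitz coordinate. They obey H\"older's inequality, and are dominated by $L^p_tL^\infty_x$.

\begin{prop}\label{smooth}
If $\varpi\la^{1/2}$ is sufficiently small, then $\|u\|_{\RR^2(\varpi)}\lesssim\la^{1/4}\mathcal N$.
\end{prop}

\begin{proof}
Let $p=-ih(D)u$, and let $A'\geq1$ be a mollification of $A$ at scale $\la^{-1}$. Then $\la^{1/2}|A-A'|+\la^{-1/2}|A'_x|\lesssim\Theta$. Since $h(D)^2u=iu_x$, the bounds \eqref{com2} give
$$D_tu=A'p+f_1,\qquad D_tp=-iA'u_x+\la^{1/2}f_2,\qquad\|(f_1,f_2)\|_{L^1L^2}\lesssim\mathcal N.$$
So the density $j=\Im(\bar up)$ satisfies
$$\D_tj+\D_x\big(\beta j+\tfrac12A'|u|^2\big)=\beta_xj+\tfrac12A_x'|u|^2+\Im(\bar f_1p+\la^{1/2}\bar uf_2).$$
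The right side is $O(\la^{1/2}\mathcal N^2)$ in $L^1_{t,x}$.

Integrate over the region to the left of a curve $\gamma(t)=\Phi(t,y(t))$ with $|\dot y|\leq\varpi$. Since $|\dot\gamma-\beta|\leq2\varpi$,
$$\int_I|u(t,\gamma(t))|^2dt\lesssim\la^{1/2}\mathcal N^2+\varpi\|u\|_{\RR^2}\|p\|_{\RR^2}.$$
By stability, $\|p\|_{\RR^2}\lesssim\la^{1/2}\|u\|_{\RR^2}$, which is finite by Bernstein's inequality. Take the supremum over $\gamma$ and absorb the last term.
\end{proof}

\section{Wave Packet Analysis}\label{s:wp}

In this section we prove Strichartz estimates for \eqref{lin}, assuming regularity of the coefficients only along slow curves.

\begin{prop}\label{linstr}
There are large constants $C_1,\la_0$ and a small $\eps>0$ with the following property. Let $\la\geq\la_0$ and $\RR^1=\RR^1(C_1\la^{-1/2})$. Suppose that $\beta_x=e_1+e_2$ and $A=A_1+A_2$, where the summands are smooth and bounded with their derivatives, and
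\begin{equation}\label{hyp}
\la^{1/4}\|e_1\|_{\RR^1}+\la^{-1/2}\|\D_xe_2\|_{\RR^1}+\la^{-1/4}\|\D_xA_1\|_{\RR^1}+\la^{1/2}\|A_2\|_{L^1L^\infty}+\|\Theta\|_{L^1}\leq\eps.
\end{equation}
Then $\|u\|_{L^4(I;L^\infty)}\lesssim\la^{3/8}\mathcal N$.
\end{prop}

Note that \eqref{hyp} implies $T\leq\eps$.

\subsection{Symbol truncation}
Let $\ell=\la^{-3/4}$. Mollify $\beta$ and $A$ at scale $\ell$ with an even nonnegative Schwartz function, whose spectrum lies in $[-1,1]$. Call the results $\beta^\flat$ and $A^\flat\geq1$. Define
$$\kappa=\mathcal K_{1/\ell}\big(\la^{1/4}|e_1|+\la^{-1/2}|\D_xe_2|+\la^{-1/4}|\D_xA_1|\big)+\la^{1/2}\|A_2\|_{L^\infty}+\Theta.$$
Then $\|\kappa\|_{\RR^1}\lesssim\eps$ by stability, and
\begin{equation}\label{slow}
\kappa(t,x)\lesssim\langle(x-x')/\ell\rangle^2\kappa(t,x').
\end{equation}
Moreover, for $j\geq1$,
\begin{equation}\label{major}
\la|\beta-\beta^\flat|+\la\ell^{j+1}|\D_x^{j+1}\beta^\flat|+\la^{1/2}|A-A^\flat|+\la^{1/2}\ell^j|\D_x^jA^\flat|\lesssim_j\kappa.
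\end{equation}
Indeed, each term is a convolution at scale $\ell$ which annihilates constants, and in the case of $\beta$ also linear functions. So it can be written as a rapidly decaying average of $e_1$, $\D_xe_2$, $\D_xA_1$ and $A_2$. The powers match because $\la\ell=\la^{1/4}$, $\la\ell^2=\la^{-1/2}$ and $\la^{1/2}\ell=\la^{-1/4}$.

Let $H=\beta^\flat\xi+A^\flat h(\xi)$ and
$$\LL=\D_t+iH(t,x,D)+\tfrac12\beta^\flat_x+\tfrac i2[h(D),A^\flat].$$
The spatial part of $\LL$ is skew-adjoint, so $\LL$ has a unitary propagator $\UU(t,t')$. Let $\tP$ be a real smooth multiplier, equal to $1$ on $J_1$ and supported in $J_2$. By \eqref{com2}, $\|[\LL,\tP]\|_{L^2\to L^2}\lesssim\Theta$.

\subsection{The Hamilton flow}
Fix a packet width $\varrho$ with $C_2\la^{-1}\leq\varrho\leq\ell$, where $C_2$ is large. Fix also an interval $I'\subseteq I$ with $|I'|\leq\eps(\varrho/\ell)^2$, and a time $t'\in I'$. For $z=(x,\xi)$, let $\chi_tz=(x_t,\xi_t)$ be the Hamilton flow of $H$ starting at time $t'$. It preserves Lebesgue measure. We use the distance
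$$d(z,z')=|x-x'|/\varrho+\varrho|\xi-\xi'|.$$

Put $\kappa'=\kappa+(\ell/\varrho)^2$. By \eqref{major},
\begin{equation}\label{symb}
\varrho^{j-k}|\D_x^j\D_\xi^kH|\lesssim_{j,k}\kappa'\qquad(j+k\geq2,\ \xi\in J_{10}).
\end{equation}
Since $|H_x|\lesssim\la\Theta$ on $J_{10}$, a trajectory whose frequency is in $J_j$ at one time stays in $J_{j+1}$, for $j\leq9$.

Next, $\dot x_t=\beta^\flat(t,x_t)+w(t)$ with $|w|\lesssim\la^{-1/2}$, and $|\beta-\beta^\flat|\lesssim\ell\Theta$. By Gronwall's inequality, $x_t$ stays within $O(\ell)$ of the solution of $\dot\gamma=\beta(t,\gamma)+w(t)$ with the same data. For $C_1$ large, $\gamma$ is one of the curves defining $\RR^1$. So \eqref{slow} gives
\begin{equation}\label{ray}
\int_{I'}\kappa'(t,x_t)\,dt\lesssim\eps.
\end{equation}

Now linearize the flow in the variables $(x/\varrho,\varrho\xi)$. By \eqref{symb} and \eqref{ray}, its differential is $I+O(\eps)$ on $\R\times J_8$. Hence $\chi_t$ is bilipschitz there with respect to $d$. Finally,
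$$\tfrac d{dt}\D_\xi x_t=H_{x\xi}\D_\xi x_t+H_{\xi\xi}\D_\xi\xi_t,$$
where $\D_\xi\xi_t\approx1$, and $H_{\xi\xi}$ has a fixed sign and size $\la^{-3/2}$. Therefore
\begin{equation}\label{twist}
|\D_\xi x_t|\approx\la^{-3/2}|t-t'|\quad\text{on }\R\times J_8.
\end{equation}

\subsection{Transport of wave packets}
Fix a Schwartz function $\psi$ with spectrum in $[-1,1]$ and $\|\psi\|_{L^2}^2=1/2\pi$. Let
$$\psi_z(y)=\varrho^{-1/2}e^{i\xi(y-x)}\psi((y-x)/\varrho),\qquad\WW u(z)=\langle u,\psi_z\rangle.$$
Then $\WW$ is an isometry from $L^2(\R)$ to $L^2(\R^2)$.

\begin{lem}\label{packet}
Let $F(z)=\sup_{t\in I'}|\WW u(t,\chi_tz)|$. For any $u\in C(I';L^2)$ and $z\in\R\times J_5$,
$$F(z)\leq|\WW u(t',z)|+\int_{I'}|\WW\LL u(t,\chi_tz)|\,dt+C\eps\int\langle d(z,z')\rangle^{-5}F(z')\,dz'.$$
\end{lem}

\begin{proof}
Let $\Psi(t)=e^{i\vartheta(t)}\psi_{\chi_tz}$, where $\dot\vartheta=\xi_t\dot x_t-H$. Remove the modulation and rescale to $Y=(y-x_t)/\varrho$. By Hamilton's equations, $\D_t+iH(t,y,D)$ then acts on $\psi$ as $ir(Y,D_Y)$, where
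$$r(Y,\eta)=H(x_t+\varrho Y,\xi_t+\eta/\varrho)-(H+\varrho YH_x+\varrho^{-1}\eta H_\xi)(x_t,\xi_t).$$
By \eqref{symb} and \eqref{slow}, $r$ and all its derivatives are $O(\kappa'(t,x_t)\langle Y\rangle^4)$ for $|\eta|\leq1$. So $r(Y,D_Y)\psi$ is $\kappa'(t,x_t)$ times a function bounded in the Schwartz class, with spectrum in $[-2,2]$. The last two terms of $\LL$ give expressions of the same form, by \eqref{major} and the kernel formula for $[h(D),A^\flat]$.

It follows that
$$|\langle\psi_{z''},\LL\Psi\rangle|\lesssim\kappa'(t,x_t)\langle d(\chi_tz,z'')\rangle^{-5}.$$
The left side vanishes unless $z''\in\R\times J_7$, in which case $z''=\chi_tz'$ with $z'\in\R\times J_8$. Since $\WW$ is an isometry and $\chi_t$ is bilipschitz,
$$|\langle u,\LL\Psi\rangle|\lesssim\kappa'(t,x_t)\int\langle d(z,z')\rangle^{-5}|\WW u(t,\chi_tz')|\,dz'.$$
Now integrate $\frac d{dt}\langle u,\Psi\rangle=\langle\LL u,\Psi\rangle+\langle u,\LL\Psi\rangle$ in time, and use \eqref{ray}.
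\end{proof}

We draw two consequences. The first is a dispersive estimate.

\begin{lem}\label{disp}
We have $\|\tP\UU(t,t')\tP\|_{L^1\to L^\infty}\lesssim\la^{3/4}|t-t'|^{-1/2}$.
\end{lem}

\begin{proof}
Let $I'$ be the interval with endpoints $t,t'$, and take $\varrho=\ell(|t-t'|/\eps)^{1/2}\leq\ell$. It suffices to obtain the bound $C_\eps\varrho^{-1}$. If $\varrho\la<C_2$, this follows from Bernstein's inequality and unitarity.

Otherwise, let $u=\UU(\cdot,t')\tP\delta_y$. Then
$$|\WW u(t',z)|\lesssim\varrho^{-1/2}\langle(x-y)/\varrho\rangle^{-2},\qquad F\lesssim\|u\|_{L^2}\lesssim\la^{1/2}.$$
Consider the weight
$$\mathfrak m(z)=\langle(x-y)/\varrho\rangle^{-2}+(\varrho\la)^{1/2}\langle\varrho\operatorname{dist}(\xi,\R\setminus J_5)\rangle^{-2}.$$
It satisfies $\mathfrak m(z')\lesssim\langle d(z,z')\rangle^2\mathfrak m(z)$, and $F/\mathfrak m$ is bounded. For $\xi\notin J_5$ we have $F\lesssim\varrho^{-1/2}\mathfrak m$ trivially. For $\xi\in J_5$, Lemma \ref{packet} gives
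$$F/\mathfrak m\lesssim\varrho^{-1/2}+\eps\sup(F/\mathfrak m).$$
Hence $F\lesssim\varrho^{-1/2}\mathfrak m$ everywhere.

Now reconstruct $\tP u(t)$ from $\WW u(t)$. Only trajectories starting in $\R\times J_4$ contribute, so
$$|\tP u(t,y')|\lesssim\varrho^{-1}\int_{\R\times J_4}\langle(y'-x_t)/\varrho\rangle^{-2}\big(\langle(x-y)/\varrho\rangle^{-2}+(\varrho\la)^{-3/2}\big)\,dx\,d\xi.$$
For the first term, integrate first in $\xi$, where $|\D_\xi x_t|\approx\eps\varrho^2$ by \eqref{twist}. The double integral is then $O(\eps^{-1})$. For the second term, integrate first in $x$, where $\D_xx_t\approx1$. The double integral is then $O((\varrho\la)^{-1/2})$.
\end{proof}

The second is a weighted estimate, which will control the errors from the truncation.

\begin{lem}\label{kato}
If $u$ has frequencies in $J_2$ and $\LL u=f+g$, then
$$\|\kappa^{1/2}u\|_{L^2_{t,x}}\lesssim\|u(0)\|_{L^2}+\|f\|_{L^1L^2}+\eps\|\kappa^{-1/2}g\|_{L^2_{t,x}}.$$
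\end{lem}

\begin{proof}
Take $\varrho=\ell$, $I'=I$ and $t'=0$. Then $F$ is supported in $\R\times J_4$. By Plancherel's theorem in $\xi$ and \eqref{slow},
$$\|\kappa^{\pm1/2}\WW g\|_{L^2}\approx\|\kappa^{\pm1/2}g\|_{L^2}.$$
By \eqref{ray} and Cauchy-Schwarz,
$$\int_I|\WW g(t,\chi_tz)|\,dt\lesssim\eps^{1/2}\|(\kappa^{-1/2}\WW g)(t,\chi_tz)\|_{L^2_t}.$$
Since $\kappa$ is bounded, the proof of Lemma \ref{packet} shows that $F\in L^2$. So we may take $L^2$ norms in that lemma and absorb the last term. This gives
$$\|F\|_{L^2}\lesssim\|u(0)\|_{L^2}+\|f\|_{L^1L^2}+\eps^{1/2}\|\kappa^{-1/2}g\|_{L^2_{t,x}}.$$
Finally, $\|\kappa^{1/2}\WW u\|_{L^2_{t,z}}\lesssim\eps^{1/2}\|F\|_{L^2}$ by \eqref{ray}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linstr}]
Since $u=\tP u$, equation \eqref{lin} gives $\LL u=f'+\tP g$, where $\|f'\|_{L^1L^2}\lesssim\mathcal N$ and
$$g=(\beta^\flat-\beta)u_x+i(A^\flat-A)h(D)u.$$
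By \eqref{slow}, smooth multipliers at frequency $\la$ are bounded in $L^2$ with the weights $\kappa^{\pm1/2}$. So \eqref{major} gives $\|\kappa^{-1/2}g\|_{L^2_{t,x}}\lesssim\|\kappa^{1/2}u\|_{L^2_{t,x}}$. Applying Lemma \ref{kato} and absorbing, we find $\|\kappa^{-1/2}g\|_{L^2_{t,x}}\lesssim\mathcal N$.

For $\phi\in L^2$ we have
$$\|\tP\UU(t,0)\phi\|_{L^4L^\infty}\lesssim\la^{3/8}\|\phi\|_{L^2},\qquad\|\kappa^{1/2}\tP\UU(t,0)\phi\|_{L^2_{t,x}}\lesssim\|\phi\|_{L^2}.$$
The first bound follows from Lemma \ref{disp}, the $TT^*$ argument and the Hardy-Littlewood-Sobolev inequality. The second is Lemma \ref{kato} with source $[\LL,\tP]\UU(t,0)\phi$.

Compose the first bound with the dual of the second. The Christ-Kiselev lemma \cite{CK} states that an integral operator bounded from $L^p_t$ to $L^q_t$, with $p<q$, remains bounded after truncation to $t'<t$. Thus
$$\Big\|\int_0^t\tP\UU(t,t')\tP g(t')\,dt'\Big\|_{L^4L^\infty}\lesssim\la^{3/8}\|\kappa^{-1/2}g\|_{L^2_{t,x}}.$$
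Duhamel's formula for $\LL$ completes the proof.
\end{proof}

\section{Strichartz Estimates}\label{s:str}

We return to a smooth solution of \eqref{ww}, and first verify \eqref{hyp}.

\begin{prop}\label{verify}
Suppose that $\EE_{5/8}+\|U\|_{L^\infty}\leq K$ on $I$, and that $\|N\|_{L^4(I)}\leq L$. If $T\leq T(K,L)$, then for all $\la\geq2$,
\begin{equation}\label{dyadic}
\|u^\pm_\la\|_{L^4L^\infty}\leq C_K\la^{3/8}\big(\|u^\pm_\la(0)\|_{L^2}+\|f^\pm_\la\|_{L^1L^2}\big).
\end{equation}
\end{prop}

\begin{proof}
Take $s=5/8$. We have $\Theta\lesssim N^2$ and $\int_IN^2\leq T^{1/2}L^2$, so $\|\Theta\|_{L^1}$ is small when $T$ is. Let $\RR^p=\RR^p(C_1\la^{-1/2})$. Let $\theta$ be a small dyadic number, to be chosen, and assume that $\la\geq\theta^{-4}$. In Steps 1--3, constants may depend on $L$, but not on $\theta$.

\emph{Step 1. Local smoothing.} Propositions \ref{reduce} and \ref{smooth} give $\|u^\pm_\nu\|_{\RR^2}\lesssim\nu^{1/4-5/8}$ for $\nu\ll\la$. By \eqref{recP} and stability,
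\begin{equation}\label{lsR}
\|R_\nu\|_{\RR^2}+\|b_\nu\|_{\RR^2}\lesssim\nu^{-7/8},\qquad\nu\leq\theta\la.
\end{equation}
For bounded $\nu$ this is trivial.

\emph{Step 2. The Taylor coefficient.} Let $A_1=1+B(R_{\leq\theta\la},\bar R_{\leq\theta\la})$ and $A_2=A-A_1$. By Lemma \ref{multi} and \eqref{lsR},
$$\|\D_xA_1\|_{\RR^1}\lesssim\sum_{\mu\leq\nu\leq\theta\la}\nu^{1/8}\mu^{1/8}\lesssim(\theta\la)^{1/4},\qquad\|A_2\|_{L^\infty}\lesssim(\theta\la)^{-1/2}N^2.$$

\emph{Step 3. The vector field.} Repeat \eqref{type1} and \eqref{type2} in $\RR^1$. Place the factor $N^2$ in $L^2_t$, and use \eqref{lsR} for the remaining factor. For $\nu\leq\theta\la$ this gives
$$\|E^\nu\|_{\RR^1}\lesssim\nu^{1/2}\nu^{-7/8}+\nu^{-1/2}\sum_{\mu\leq\nu}\mu^{1/8}\log(2\nu/\mu)\lesssim\nu^{-3/8}.$$
For $\nu>\theta\la$, \eqref{Enu} gives $\|E^\nu\|_{L^1L^\infty}\lesssim T^{1/4}\nu^{-1/4}$.

Choose a dyadic $\mu\approx\la^{3/4}$, and set
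$$e_2=(A^{-1})_{\leq\mu}\sum_{\nu\leq\mu}E^\nu,\qquad e_1=e-e_2.$$
We have $\|A^{-1}\|_{C^{1/2}}+\sum_\nu\|E^\nu\|_{L^\infty}\lesssim N^2$, and $N^4$ is integrable. Therefore
$$\|\D_xe_2\|_{\RR^1}\lesssim\mu^{1/2}+\mu^{5/8},\qquad\|e_1\|_{\RR^1}\lesssim\mu^{-1/2}+\mu^{-3/8}+T^{1/4}(\theta\la)^{-1/4}.$$

\emph{Step 4. Choice of constants.} The left side of \eqref{hyp} is now at most
$$C_{K,L}\big(\theta^{1/4}+\la^{-1/32}+\theta^{-1/2}T^{1/4}\big).$$
Choose $\theta$ small, then $\la_1$ large, then $T\leq\la_1^{-1/2}$ small. For $\la\geq\la_1$, Proposition \ref{linstr} gives \eqref{dyadic}. For $\la<\la_1$, use \eqref{energy} and Bernstein's inequality, since $T^{1/4}\la^{1/2}\leq\la^{3/8}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Work on a subinterval of the interval of existence on which the hypotheses of Proposition \ref{verify} hold. By \eqref{energy}, \eqref{dyadic}, \eqref{recB} and Minkowski's inequality,
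\begin{gather}
\|u(t)\|_s\leq\|u(0)\|_s+C\int_0^tN^2\EE_s\,dt',\label{b1}\\
\|W_\al\|_{L^4B^{s-3/8}_{\infty,2}}+\|R\|_{L^4B^{s+1/8}_{\infty,2}}\lesssim\big(1+\|N\|_{L^2}^2\big)\sup_I\EE_s.\label{b2}
\end{gather}

First let $s=5/8$. Interpolating between \eqref{field} and the $\XX^{5/8}$ bound, we see that $(W,R)$ moves by at most $C_KT^{1/26}$ in $\XX^{9/16}$. So for small $T$, the solution remains admissible, $\|U\|_{L^\infty}\leq2K_1$, and $K_0$ may be taken to depend only on $K_1$. Then \eqref{b1} and Proposition \ref{recover} give
$$\EE_{5/8}+\|U\|_{L^\infty}\leq C(K_1)+C_KT^{1/2}L^2.$$
If $T^{1/2}L^2\leq1$, then \eqref{b2} gives $\|N\|_{L^4}\leq C'_K$. Choose $K=4C(K_1)$, then $L=2C'_K$, then $T$ small. Both hypotheses are improved by a factor of $2$. By continuity, they hold on $[0,T]$ for as long as the solution exists.

For larger $s$, we induct in steps of $1/16$, on the same interval. By \eqref{b1} and Proposition \ref{recover},
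$$\EE_s(t)\lesssim\EE_s(0)+\int_0^tN^2\EE_s\,dt'.$$
Gronwall's inequality and \eqref{b2} give \eqref{str}. The case $s=2$ shows that the smooth solution continues up to time $T$.
\end{proof}

\section{Local Well-Posedness}\label{s:lwp}

In this section we estimate the linearized equation and prove Theorem \ref{lwp}.

\subsection{The linearized equation}
Let $(w,\dot R)$ be the derivative, with respect to a parameter, of a family of smooth solutions as in Theorem \ref{main}.

\begin{prop}\label{linest}
We have $\|(w,\dot R)\|_{L^\infty(I;\XX^{-1})}\lesssim_{K_1}\|(w,\dot R)(0)\|_{\XX^{-1}}$.
\end{prop}

The proof uses a dyadic, variable coefficient version of the cubic energy correction in \cite{HIT}. For small data, a balanced estimate at a different regularity is proved in \cite{AIT}.

\begin{proof}
Take $s=5/8$, so that $\EE\lesssim1$ and $\int_IN^2\lesssim1$.

\emph{Step 1. The quadratic energy.} The diagonal variable $r$ of \cite{HIT} is holomorphic, with $r_\al=Z_\al\dot R-R_\al w$. By the linearized equations in \cite[Section 2.1]{HIT}, the function $U(D_tw+\bar Ur_\al+\omega w)$ is real, and $D_tr-iAUw$ is purely imaginary. Hence $\varphi=\Re r$ and $\zeta=-\Im(\bar Z_\al w)$ satisfy
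\begin{equation}\label{reallin}
D_t\varphi=c\zeta,\qquad(D_t+b_\al)\zeta=-|D|\varphi.
\end{equation}
Since $\zeta=-|Z_\al|^2\Im(Uw)$ and $Uw$ is holomorphic, $\|\zeta\|_{L^2}\approx\|w\|_{L^2}$. With \eqref{low}, this gives
$$\YY^2:=\int c\zeta^2+\varphi|D|\varphi\,d\al\approx\|(w,\dot R)\|_{\XX^{-1}}^2.$$
By \eqref{DU}, $D_tc=c(b_\al+e-2M)$. Therefore
\begin{align}
\frac d{dt}\YY^2&=\int c(e-2M)\zeta^2-2b\,\varphi_\al|D|\varphi\,d\al\nonumber\\
&=O(N^2\YY^2)+4\Im\sum_\la\int\bar\bb_\la(\pi^\la)^2\,d\al,\label{dY}
\end{align}
where we write
$$\pi^\la=\D S_{\leq2\la}P\varphi,\qquad q^\la=S_{\leq2\la}P\zeta.$$
Here we used that the frequencies of two holomorphic factors cannot exceed, in size, that of their product. Note that $\|q^\la\|_{L^2}+\la^{-1/2}\|\pi^\la\|_{L^2}\lesssim\YY$.

\emph{Step 2. Equations for $q^\la$ and $\pi^\la$.} Let $D^\la=\D_t+b_{\leq\la}\D_\al$. The operator $\Gamma=\D S_{\leq2\la}P$ has kernel $O(\la^2\langle\la h\rangle^{-2})$. So for $(g,\gamma)=(b,3/4)$ or $(c,1/4)$,
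$$\|\Gamma(gf)-g_{\leq\la}\Gamma f\|_{L^2}\lesssim\la^{1-\gamma}n_\la\|f\|_{L^2}.$$
Apply $S_{\leq 2\la}P$ to the second equation in \eqref{reallin} and $\Gamma$ to the first, and use this bound with $f=\zeta$ and $f=\D\varphi_{\leq16\la}$. The remaining term $\Gamma(b\,\D\varphi_{>16\la})$ is bounded by $\la\sum_{\nu>\la}\nu^{-1/4}n_\nu\YY$. We obtain
\begin{equation}\label{qpi}
\|D^\la q^\la+i\pi^\la\|_{L^2}\lesssim\la^{1/4}n_\la\YY,\qquad\|D^\la\pi^\la-c_{\leq\la}\D q^\la\|_{L^2}\lesssim\la^{3/4}n_\la\YY.
\end{equation}

\emph{Step 3. Equations for the background.} We claim that for large $\la$, with errors in $L^\infty$,
\begin{equation}\label{back}
\begin{gathered}
D^\la\bb_\la=-iA_{\leq\la}v_\la+O(\la^{-1/2}n_\la^2),\qquad D^\la A_{\leq\la}=O(N^2),\\
A_{\leq\la}D^\la v_\la=c_{\leq\la}\D\bb_\la+\Pi_\la(AX)+O(n_\la^2).
\end{gathered}
\end{equation}
Here $X=\Delta(|U|^2,\bb_\al)-\Delta(b,v_\al)$, so that $\|X\|_{L^\infty}\lesssim N^2$.

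Proposition \ref{nf} and \eqref{com} show that $\Pi_\la D_t\bb+iA_{\leq\la}v_\la$ is $O(\la^{-9/8}N^2)$ in $L^2$. They also show that $\Pi_\la(D_tv-|U|^2\bb_\al)$ is $O(\la^{-5/8}N^2)$ in $L^2$. Both have frequencies $O(\la)$, so Bernstein's inequality applies, and $\la^{-1/8}N^2\leq n_\la^2$.

Next, suppose that $\|g_\nu\|_{L^\infty}\lesssim\nu^{-\gamma}n_\nu$ and $\|f_\nu\|_{L^\infty}\lesssim\nu^{\gamma'}n_\nu$, with $\gamma,\gamma'\in\{1/4,3/4\}$. The paraproduct decomposition gives
$$\Pi_\la(gf)=g_{\leq\la}\Pi_\la f+\Pi_\la\Delta(g,f)+O(\la^{\gamma'-\gamma}n_\la^2).$$
Apply this to $b\bb_\al$, $bv_\al$ and $|U|^2\bb_\al$. For the first product, the diagonal term is $O(\la^{-1/2}n_\la^2)$. For the other two, the diagonal terms make up $X$. Since $\|A\|_{C^{1/8}}\lesssim1$, we have $A_{\leq\la}\Pi_\la X=\Pi_\la(AX)+O(\la^{-1/8}N^2)$. Also $A_{\leq\la}(|U|^2)_{\leq\la}=c_{\leq\la}+O(\la^{-1/4}n_\la)$. This proves the equations for $\bb_\la$ and $v_\la$.

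Finally, $D_ta=A(e-M)=O(N^2)$. The difference $S_{\leq\la}(ba_\al)-b_{\leq\la}\D a_{\leq\la}$ is $O(\|b\|_{C^{3/4}}\|a\|_{C^{3/8}})=O(N^2)$. This proves \eqref{back}.

\emph{Step 4. The correction.} Define
$$\mathcal Q=\sum_{\la\geq\la_2}\int\bar\bb_\la q^\la\pi^\la+\tfrac12A_{\leq\la}\bar v_\la(q^\la)^2\,d\al.$$
Then $|\mathcal Q|\lesssim\la_2^{-1/8}\YY^2$. Fix $\la_2$ so that $4|\mathcal Q|\leq\YY^2/2$. Differentiate each term using $\frac d{dt}\int G=\int(D^\la+\D b_{\leq\la})G$, \eqref{qpi} and \eqref{back}. The two terms $\pm iA_{\leq\la}\bar v_\la q^\la\pi^\la$ cancel. Up to errors $O(n_\la^2\YY^2)$, there remains
$$\int-i\bar\bb_\la(\pi^\la)^2+\tfrac12c_{\leq\la}\D\big(\bar\bb_\la(q^\la)^2\big)+\tfrac12\overline{\Pi_\la(AX)}(q^\la)^2\,d\al.$$
The second term is $O(n_\la^2\YY^2)$ after an integration by parts. The third terms sum exactly to
$$\tfrac12\int\overline{S_{\geq\la_2}(AX)}\,(P\zeta)^2d\al=O(N^2\YY^2).$$
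The terms with $\la<\la_2$ in \eqref{dY} are $O(\YY^2)$. Since $\sum n_\la^2\lesssim N^2$, we conclude that
$$\frac d{dt}(\YY^2-4\Re\mathcal Q)\lesssim N^2\YY^2.$$
Gronwall's inequality completes the proof.
\end{proof}

\subsection{Rough solutions}

\begin{proof}[Proof of Theorem \ref{lwp}]
We use the frequency envelope argument described in \cite{IT2}. Choose a small ball $\mathcal B$ in $\XX^{5/8}$ around the data, consisting of admissible pairs with a common bound $K_1$. For smooth data in $\mathcal B$, let $\FF_t$ be the flow. Integrating Proposition \ref{linest} along segments, we get
\begin{equation}\label{lip}
\sup_{t\in I}\|\FF_tz-\FF_tz'\|_{\XX^{-1}}\lesssim\|z-z'\|_{\XX^{-1}}.
\end{equation}

Let $z\in\XX^s$ be close to the given data. Then $z^j=S_{\leq2^j}z\in\mathcal B$ for large $j$. Put
$$c_j=2^{-j/100}+\sum_i2^{-|i-j|/100}\|S_{2^i}z\|_{\XX^s}.$$
By \eqref{lip} and \eqref{str},
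$$\|\FF_tz^{j+1}-\FF_tz^j\|_{\XX^{-1}}\lesssim2^{-j(s+1)}c_j,\qquad\|\FF_tz^j\|_{\XX^{s+1/16}}\lesssim2^{j/16}c_j.$$
Hence the piece of $\FF_tz^{j+1}-\FF_tz^j$ at frequency $2^i$ is $O(2^{-|i-j|/16}c_j)$ in $\XX^s$. It follows that $\FF_tz^j$ converges in $C(I;\XX^s)$ to a solution $\FF_tz$, and
$$\sup_{t\in I}\|\FF_tz-\FF_tz^j\|_{\XX^s}\lesssim\|(c_i)_{i\geq j}\|_{\ell^2}.$$
The right side tends to zero uniformly for $z$ in a compact subset of $\XX^s$. For fixed $j$, the map $z\mapsto\FF_tz^j$ is continuous, by \eqref{lip} and interpolation. This proves (ii). Both \eqref{str} and \eqref{lip} pass to the limit, which proves (i) and (iii).

For uniqueness we use the error estimate for Lipschitz semigroups, as in \cite{Br}. Let $z\in C([0,T];\XX^{5/8})$ be any admissible solution. By \eqref{field}, both $z(t+h)$ and $\FF_hz(t)$ are $C^1$ functions of $h$ with values in $\XX^{-1}$, with the same derivative at $h=0$. Hence
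$$\|z(t+h)-\FF_hz(t)\|_{\XX^{-1}}=o(h),$$
uniformly in $t$. On a short interval $[t_0,t_1]$, all these states lie in a ball on which \eqref{lip} holds. The semigroup property of $\FF$ extends from smooth data by continuity. Therefore
$$\|\FF_{t_1-t-h}z(t+h)-\FF_{t_1-t}z(t)\|_{\XX^{-1}}=o(h).$$
Summing over a fine partition gives $z(t_1)=\FF_{t_1-t_0}z(t_0)$, and uniqueness follows.
\end{proof}

\section{Sharpness of the Threshold}\label{s:sharp}

In this section we prove Theorem \ref{sharp} by rescaling solitons. We use the NLS approximation of Ifrim-Tataru \cite[Theorem 3]{IT1}, with the smoothness statement that follows it there. An earlier result of this kind is due to Totz-Wu \cite{TW}.

The statement is as follows. Let $\Psi$ solve
$$i\Psi_t+\tfrac18\Psi_{xx}+\tfrac12|\Psi|^2\Psi=0$$
with data in $H^3$. Let $\tau>0$, and set $Y^\eps=\eps e^{i(t-\al)}\Psi(\eps^2t,\eps(\al-t/2))$. For all small $\eps$, there is a smooth solution of \eqref{ww} on $[0,\tau\eps^{-2}]$, with potential $Q$ given by $Q_\al=Z_\al R$, such that
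\begin{equation}\label{nls}
\begin{gathered}
\|(W-Y^\eps,Q-Y^\eps)\|_{L^2\times\dot H^{1/2}}\leq C_\tau\eps^{3/2},\\
\|W_\al\|_{H^1}+\|R\|_{\dot H^{1/2}\cap\dot H^{3/2}}\lesssim\|Y^\eps\|_{H^2}+C_\tau\eps^{3/2}.
\end{gathered}
\end{equation}

\begin{proof}[Proof of Theorem \ref{sharp}]
Fix a large $n$, and let $\tau=n^8$ and $\eta=40/\tau$. Consider the solitons
$$\Psi=2^{-1/2}e^{it/8}\operatorname{sech}x,\qquad\Psi'=e^{i\eta x-i\eta^2t/8}\Psi(t,x-\eta t/4).$$
Let $z=(W,R)$ and $z'$ be the corresponding water waves, with $\eps$ small depending on $n$. The constants below do not depend on $n$.

By \eqref{nls} and \eqref{low}, both solutions are $O(\eps^{1/2})$ in $\XX^1$. The solitons differ by $O(\eta)$ in $H^1$ at time $0$, and their centers are a distance $10$ apart at time $\tau$. Writing $R-R'=U(Q-Q')_\al+(U-U')Q'_\al$, we find
\begin{equation}\label{sep}
\|z(0)-z'(0)\|_{\XX^{-1}}\lesssim\eta\eps^{1/2},\qquad\|(z-z')(\tau\eps^{-2})\|_{\XX^{-1}}\gtrsim\eps^{1/2}.
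\end{equation}
Next, test $W$ against $\eps e^{-i\al}\phi(\eps(\al-t/2))$, where $\phi\geq0$ is a nonzero Schwartz function with compact spectrum. By \eqref{nls}, the part of $W_\al$ at frequencies near $-1$ has $L^\infty$ norm $\gtrsim\eps$ at each time in $[0,\tau\eps^{-2}]$.

Now apply the symmetry
$$(W,R)\mapsto\big(\la^{-1}W,\la^{-1/2}R\big)(\la^{1/2}t,\la\al),$$
with $\la$ chosen so that $\la^{s-1/2}\eps^{1/2}\approx1/n$. Since $s>1/2$, $\la\to\infty$ as $\eps\to0$. The new data are $O(1/n)$ in $\XX^s$, and the new time interval has length
$$T_n=\tau\eps^{-2}\la^{-1/2}\approx n^{12}\la^{4(s-5/8)}.$$
Since $s<5/8$, we can make $T_n\leq1/n$ by taking $\eps$ small. The $\XX^{-1}$ norm is homogeneous under the scaling, so by \eqref{sep} the ratio in the theorem is $\gtrsim1/\eta\to\infty$. Finally,
$$\|\D_\al W_n\|_{L^4([0,T_n];B^{s-3/8}_{\infty,\infty})}\gtrsim T_n^{1/4}\la^{s-3/8}\eps=\tau^{1/4}\la^{s-1/2}\eps^{1/2}\approx n.$$
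This completes the proof.
\end{proof}

\end{document}
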